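\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\k}{\Bbbk}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\renewcommand{\SS}{\mathcal S}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
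\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Br}{Brick}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\coh}{coh}

\begin{document}

\title[Families of bricks and strict wildness]{Families of bricks over finite-dimensional algebras and strict wildness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine what becomes of Drozd's tame--wild dichotomy when indecomposable modules are replaced by bricks and wildness by strict wildness. We prove that a finite-dimensional algebra over an algebraically closed field either is strictly wild, or has at most $\log_2 d$ parameters of bricks in every dimension $d$. The logarithm cannot be removed: for each $n$ we construct an algebra that is not strictly wild and has an $n$-parameter family of bricks of dimension $2^n$. For stable modules the classical picture returns: unless the algebra is strictly wild, all components of their moduli spaces are points or rational curves. The proofs carry Elagin's analysis of thick subcategories on curves, through finite length and simple objects, over to algebras of arbitrary global dimension.
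\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the tame--wild alternative for \emph{bricks}, that is, for modules whose only endomorphisms are scalars. Let $A$ be a finite-dimensional algebra over an algebraically closed field $\k$. The brick structures on $\k^d$ form an algebraic set $\Br_d(A)$, on which $\GL_d$ acts with orbits of dimension $d^2-1$. So the number of parameters of $d$-dimensional bricks is
$$p_A(d):=\dim\Br_d(A)-d^2+1.$$
We put $p_A(d)=0$ if there are no such bricks.

\begin{definition}
\label{def_wild}
Consider the functors $B\otimes_{\k\langle x,y\rangle}-$ on finite-dimensional $\k\langle x,y\rangle$-modules, where $B$ is an $A$-$\k\langle x,y\rangle$-bimodule, free of finite rank on the right. The algebra $A$ is \emph{wild} if one of these functors preserves indecomposability and non-isomorphy. It is \emph{strictly wild} if one of them is fully faithful. It is \emph{brick-tame} if $p_A(d)\le 1$ for all $d$.
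\end{definition}

Recall that $A$ is \emph{tame} if its indecomposable modules of each dimension lie in finitely many families parametrized by rational curves. The basic result on representation type is the following

\begin{theorem}[Drozd \cite{Dr}, see also \cite{CB}]
\label{th_drozd}
Every finite-dimensional $\k$-algebra is either tame or wild, and not both.
\end{theorem}

This theorem gives no information on the bricks of a wild algebra. For instance, a local algebra has only one brick. Wild problems with few bricks were studied by Bodnarchuk and Drozd \cite{BD}, by Chindris, Kinser and Weyman \cite{CKW}, and by Carroll and Chindris \cite{CC}; see \cite{MP} for a survey. At the other extreme, $p_A$ grows quadratically if $A$ is strictly wild. Is every algebra brick-tame or strictly wild, and if not, what lies in between? The answer is known for classes in which wild algebras are strictly wild, such as hereditary and strongly simply connected algebras \cite{Ri,BPS}. For arbitrary algebras we know of no earlier dichotomy and no earlier counterexample.

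We answer both questions. First, there is a dichotomy.

\begin{theoremintro}[See Theorem~\ref{th_main}]
\label{th_A}
For a finite-dimensional $\k$-algebra $A$ exactly one of the following holds:
\begin{enumerate}
\item $A$ is strictly wild, and for some $r$ one has $p_A(rn)\ge n^2+1$ for all $n\ge1$;
\item $p_A(d)\le\log_2 d$ for all $d\ge 1$.
\end{enumerate}
\end{theoremintro}

Thus a single family of $d$-dimensional bricks with more than $\log_2d$ parameters forces strict wildness. Second, the bound is sharp, and the literal analogue of Theorem~\ref{th_drozd} is false.

\begin{theoremintro}[See Example~\ref{ex_sharp}]
\label{th_B}
For every $n\ge1$ there is an algebra $A_n$ with $p_{A_n}(2^n)=n$ and $p_{A_n}(d)\le n$ for all $d$. For $n\ge 2$ it is neither brick-tame nor strictly wild.
\end{theoremintro}

The idea behind Theorem~\ref{th_A} comes from Elagin's classification of thick subcategories on weighted projective curves \cite{E}, which builds on his work with Lunts \cite{EL}. There, descent on a positive additive function shows that a subcategory has finite length. Its simple objects are then orthogonal bricks, and their $\Ext$-quiver controls the subcategory. Finite length breaks down when a vector bundle can be mapped onto torsion sheaves indefinitely.

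In \cite{E} the kernels and cokernels needed for the descent exist because the category is hereditary. We observe that the absence of strict wildness can take the place of heredity. If $A$ is not strictly wild, then the modules orthogonal to the general member of a family of bricks form an abelian category of finite length, whose $\Ext$-quiver has bounded valency. This reduces the problem to families that consist of simple objects of their own orthogonal category. Suppose that such a family has two parameters. After reduction to positive characteristic, we find a complete curve along which it has a suitable extension. The global sections of this extension behave like a vector bundle: they form an object of finite length with infinitely many simple quotients, which is absurd. So there is only one parameter. Fixing it halves the dimension of the problem, and this is where the logarithm comes from.

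For modules that are stable in the sense of King \cite{Ki} we obtain the conclusion that one would expect from Theorem~\ref{th_drozd}.

\begin{theoremintro}[See Theorem~\ref{th_stable}]
\label{th_C}
If $A$ is not strictly wild, then every irreducible component of every moduli space of stable $A$-modules is a point or a rational curve.
\end{theoremintro}

This was known for tame and, more generally, Schur-tame algebras \cite{CC}, where bricks lie in rational one-parameter families by assumption. The link between representation type and the geometry of moduli spaces is the subject of a conjecture of Weyman, discussed in \cite{Ch,CC}. It is shown in \cite{CC} that simple moduli spaces do not imply tameness. They do not even exclude strict wildness:

\begin{theoremintro}[See Example~\ref{ex_wild}]
\label{th_D}
There is a strictly wild algebra of dimension $16$ whose stable modules, for all weights, are exactly those of the Kronecker quiver.
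\end{theoremintro}

Several other ideas are borrowed. The passage from orthogonal bricks to abelian subcategories is Ringel's simplification \cite{Ri}. Lemma~\ref{lemma_langton} is a version of Langton's argument \cite{La} for an arbitrary torsion class. Proposition~\ref{prop_embed} is modelled on the embedding of sheaves into Kronecker modules by \'Alvarez-C\'onsul and King \cite{ACK}. Our examples use $q$-commuting generators to move a parameter, a device familiar from Schulz \cite{Sc}.

\subsection{Open questions}
The algebra in Theorem~\ref{th_B} depends on $n$. We do not know whether $p_A$ can be unbounded for a single algebra that is not strictly wild. We also do not know whether Theorem~\ref{th_C} extends to all families of pairwise orthogonal bricks, because our proof needs control over the limits of the family.

\subsection{Outline}
Section~\ref{section_background} collects facts about bricks and families. In Section~\ref{section_orthogonal} we construct the orthogonal category of a family and introduce primitive families. Section~\ref{section_curves} treats limits and global sections of families on curves. In Section~\ref{section_primitive} we show that primitive families have one parameter. Theorems~\ref{th_A} and~\ref{th_C} are proved in Section~\ref{section_main}, and Theorems~\ref{th_B} and~\ref{th_D} in Section~\ref{section_examples}.

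\section{Background and conventions}
\label{section_background}

The field $\k$ is algebraically closed, of any characteristic. Modules are left and finite-dimensional unless the context indicates otherwise. Varieties are irreducible and reduced. A statement holds for a \emph{general} point if it holds for all closed points of a dense open subset. By duality, $A$ is strictly wild if and only if $A^{\mathrm{op}}$ is.

\subsection{Background on semibricks}
A \emph{semibrick} is a set of bricks with no non-zero morphisms between different members. This is the degree zero part of the notion of a vertex-like collection from \cite{E}. A full subcategory of modules is \emph{wide} if it is closed under kernels, cokernels and extensions. Such a subcategory has finite length, and its simple objects form a semibrick. Conversely, for a semibrick $\Sigma$ the category $\Filt(\Sigma)$ of iterated extensions of its members is wide, with simple objects $\Sigma$, see \cite{Ri}.

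Two members of a semibrick are \emph{adjacent} if $\Ext^1$ between them is non-zero in at least one direction. The composition factors of an indecomposable object of a wide subcategory form a connected graph under this relation.

\begin{lemma}
\label{lemma_gabriel}
Let $\Sigma$ be a finite semibrick and $n\ge1$. There are a finite-dimensional algebra $A'$ and an $A$-$A'$-bimodule $T$, projective over $A'$, with the following properties. The functor $T\otimes_{A'}-$ is fully faithful, and every object of length $\ell\le n$ in $\Filt(\Sigma)$ is the image of an $\ell$-dimensional module. If $A'$ is strictly wild, then so is $A$.
\end{lemma}
\begin{proof}
The objects of Loewy length at most $n$ in $\Filt(\Sigma)$ form a length category with finitely many simple objects, finite-dimensional $\Hom$ and $\Ext^1$ spaces, and bounded Loewy length. Such a category is the module category of a basic finite-dimensional algebra $A'$, see \cite[8.2]{Ga}. Its inclusion into $A$-modules is exact, so it is given by a bimodule that is projective over $A'$. For the last claim compose the functors, using that projective $\k\langle x,y\rangle$-modules are free.
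\end{proof}

The next lemma is the standard five-subspace construction.

\begin{lemma}
\label{lemma_five}
Let $S_0,S_1,\ldots,S_5$ be a semibrick. Assume that $\Ext^1(S_i,S_0)\ne0$ for all $i\ge1$, or that $\Ext^1(S_0,S_i)\ne0$ for all $i\ge1$. Then $A$ is strictly wild. Hence, if $A$ is not strictly wild, a member of a semibrick is adjacent to at most eight others.
\end{lemma}
\begin{proof}
By duality it is enough to treat the first case. Choose derivations $\delta_i\colon A\to\Hom_\k(S_i,S_0)$ representing non-zero classes. For a $\k\langle x,y\rangle$-module $V$ define $f_1,\ldots,f_5\colon V\to V^2$ as
$$(1,0),\quad (0,1),\quad (1,1),\quad (1,x),\quad (1,y).$$
Let $F(V)$ be the extension of $\bigoplus_{i\ge1}S_i\otimes V$ by $S_0\otimes V^2$ given by $\sum\delta_i\otimes f_i$. The functor $F$ has the form required in Definition~\ref{def_wild}.

Since the $S_i$ form a semibrick, a morphism $F(V)\to F(V')$ induces linear maps $g_0\colon V^2\to V'^2$ and $g_i\colon V\to V'$, and is determined by them. Comparing extension classes gives $g_0f_i=f_i'g_i$. The first three equations say that $g_1=g_2=g_3$ and $g_0=g_1\oplus g_1$. The last two say that $g_4=g_5=g_1$ and that $g_1$ commutes with $x$ and $y$. So $F$ is fully faithful.
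\end{proof}

\subsection{Background on families of modules}
A \emph{family} over a variety $Y$ is a vector bundle $\MM$ with an algebra homomorphism $A\to\End(\MM)$. Its fibres $M_y$ are $A$-modules. The bar complex shows that the dimensions of $\Hom$ and $\Ext^1$ are upper semicontinuous in families. Thus if one of these spaces vanishes at some point, it vanishes at a general point. We write $\Rep_d(A)$ for the algebraic set of all module structures on $\k^d$.

Let $\MM$ be a family of $d$-dimensional bricks. The points of $\Br_d(A)$ isomorphic to fibres of $\MM$ form an irreducible constructible set $Z(\MM)$, namely the image of the frame bundle. Put $p(\MM):=\dim Z(\MM)-d^2+1$. The theorem on dimensions of fibres gives
\begin{equation}
\label{eq_fibres}
\dim\{y\in Y\mid M_y\cong M_x\}=\dim Y-p(\MM)\quad\text{for general $x\in Y$.}
\end{equation}
We call $\MM$ \emph{non-constant} if $p(\MM)\ge1$. In this case a general fibre is not isomorphic to any module fixed in advance. The following fact is known, compare \cite{GLS}.

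\begin{lemma}
\label{lemma_generic}
If $\MM$ is a non-constant family of bricks over $Y$, then $\Hom(M_x,M_y)=0$ for general $(x,y)\in Y\times Y$.
\end{lemma}
\begin{proof}
Otherwise, by semicontinuity, $\dim\Hom(M_x,M_y)=1$ on a neighbourhood of the diagonal. These spaces then form a line bundle. A local generator is an isomorphism on the diagonal, hence on a dense open set. This contradicts~\eqref{eq_fibres}.
\end{proof}

\section{The orthogonal category of a family of bricks}
\label{section_orthogonal}

Here we construct the finite length category on which the rest of the paper relies.

\begin{definition}
For a family $\MM$ over $Y$ put
\begin{align*}
\TT(\MM)&:=\{X\mid \Hom(X,M_y)=0\ \text{for general $y$}\},\\
\FF(\MM)&:=\{X\mid \Hom(M_y,X)=0\ \text{for general $y$}\},
\end{align*}
and $\SS(\MM):=\TT(\MM)\cap\FF(\MM)$.
\end{definition}

In both definitions ``general $y$'' may be replaced by ``some $y$''. So the three classes define open subsets of each $\Rep_e(A)$. They are closed under extensions, $\TT(\MM)$ is closed under quotients, and $\FF(\MM)$ is closed under submodules. They do not change if $\MM$ is pulled back along a dominant morphism.

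The proof of the next proposition is the descent of \cite[Prop.~3.10]{EL} and \cite[Section~4]{E}, with Lemma~\ref{lemma_five} used in place of heredity.

\begin{prop}
\label{prop_wide}
Assume that $A$ is not strictly wild. Let $\MM$ be a non-constant family of bricks and $\SS=\SS(\MM)$. Then
\begin{enumerate}
\item for each $X\in\SS$ one has $\Ext^1(X,M_y)=\Ext^1(M_y,X)=0$ for general $y$;
\item $\SS$ is wide, and contains $M_x$ for general $x$.
\end{enumerate}
\end{prop}
\begin{proof}
We prove (1) by induction on $\dim X$. Suppose that $X$ is a brick. By Lemma~\ref{lemma_generic}, the modules $X,M_{y_1},\ldots,M_{y_5}$ form a semibrick for general $(y_1,\ldots,y_5)$. So (1) follows from Lemma~\ref{lemma_five} and semicontinuity.

If $X\ne0$ is not a brick, it has a non-zero non-invertible endomorphism. Let $I$ be its image and $K$ its kernel; both are smaller than $X$. The module $I$ is a quotient and a submodule of $X$, so $I\in\SS$ and (1) holds for $I$. The exact sequence
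\begin{equation}
\label{eq_kernel}
\Hom(X,M_y)\to\Hom(K,M_y)\to\Ext^1(I,M_y)
\end{equation}
shows that $K\in\TT(\MM)$. Since $K\subset X$, we get $K\in\SS$. Thus (1) holds for $K$ and $I$, and therefore for $X$.

For (2), take any morphism $X\to X'$ in $\SS$. Its image $I$ lies in $\SS$ as before. Its kernel lies in $\SS$ by (1) and \eqref{eq_kernel}, and the argument for the cokernel is dual. The last claim follows from Lemma~\ref{lemma_generic}.
\end{proof}

\begin{definition}
Assume that $A$ is not strictly wild. A non-constant family of bricks $\PP$ is \emph{primitive} if all its fibres are simple objects of $\SS(\PP)$.
\end{definition}

\begin{lemma}
\label{lemma_quotient}
Assume that $A$ is not strictly wild, and let $\MM$ be a non-constant family of bricks over $Y$. After pullback along a dominant morphism, $\MM$ has a primitive quotient family $\PP$ with $\SS(\MM)\subset\SS(\PP)$.
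\end{lemma}
\begin{proof}
We use induction on $d=\rank\MM$. Shrink $Y$ so that all $M_y$ lie in $\SS=\SS(\MM)$. Then each $M_y$ has a quotient that is simple in $\SS$. Membership in $\SS$ is an open condition, so being simple in $\SS$ is a constructible one. Hence, for some $e$, the scheme of $e$-dimensional quotient modules of fibres of $\MM$ contains a variety that dominates $Y$ and parametrizes only simple objects of $\SS$.

Let $\BB$ be the universal quotient over this variety. It is a family of bricks. It is non-constant, because a fixed object of $\SS$ receives no non-zero map from a general $M_y$. If $e=d$, then $\BB$ is primitive. In any case an object of $\SS$ has finitely many composition factors, and a general fibre of $\BB$ is not one of them. Therefore $\SS\subset\SS(\BB)$, and for $e<d$ we apply the induction hypothesis to $\BB$.
\end{proof}

\section{Families of modules on curves}
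\label{section_curves}

In this section $A$ is an arbitrary finite-dimensional algebra.

\subsection{Lattices}
Put $R=\k[[t]]$ and $K=\k((t))$. Let $M_K$ be an $A\otimes K$-module of finite dimension over $K$. A \emph{lattice} in $M_K$ is a finitely generated $A\otimes R$-submodule $\LL$ that spans $M_K$. Its \emph{fibre} is the $A$-module $\LL/t\LL$. A family on a dense open subset of a smooth projective curve gives such a module $M_K$ at each missing point. Choosing a lattice at each of these points extends the family to the whole curve.

Fix a class $\TT$ of $A$-modules that contains $0$ and is closed under quotients and extensions.

\begin{lemma}
\label{lemma_descent}
Let $K'=\k((t'))$ be a finite extension of $K$. If $M_K\otimes_KK'$ has a lattice with fibre in $\TT$, then so does $M_K$.
\end{lemma}
\begin{proof}
Let $\LL'$ be such a lattice and $e=[K':K]$. Over $R$ it is a lattice in $M_K^{\oplus e}$. The module $\LL'/t\LL'$ is filtered by copies of $\LL'/t'\LL'$, so it lies in $\TT$. The projection of $\LL'$ to one summand $M_K$ is a lattice whose fibre is a quotient of $\LL'/t\LL'$.
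\end{proof}

\begin{lemma}
\label{lemma_langton}
At least one of the following holds:
\begin{enumerate}
\item $M_K$ has a lattice with fibre in $\TT$;
\item some non-zero quotient of $M_K$ has a lattice whose fibre has no non-zero submodule in $\TT$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose any lattice $\LL$ and put $\Pi=M_K/\LL$. Let $\Pi_0$ be the sum of all finite-dimensional $A$-submodules of $\Pi$ that lie in $\TT$. This sum is a directed union. It is an $R$-submodule, since $R$ acts by $A$-linear maps.

The quotient $\Pi/\Pi_0$ has no non-zero submodule in $\TT$. Indeed, let $X'\in\TT$ be a submodule, and choose a finite-dimensional submodule $X\subset\Pi$ with image $X'$. Then $X\cap\Pi_0$ is contained in some $T\subset\Pi_0$ with $T\in\TT$. The module $X+T$ is an extension of $X'$ by $T$. So it lies in $\Pi_0$, and $X'=0$.

Suppose that $\Pi_0=\Pi$. Then $t^{-1}\LL/\LL$ is contained in a submodule $T\in\TT$. Replacing $T$ by the finite sum $\sum_i t^iT$, we may assume that $T=\LL'/\LL$ for a lattice $\LL'$. Since $\LL\subset t\LL'$, the fibre of $\LL'$ is a quotient of $T$, and (1) holds.

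Suppose that $\Pi_0\ne\Pi$, and write $\Pi_0=\LL_0/\LL$. As $R$ is complete, the $R$-module $\LL_0$ is the direct sum of a finitely generated module and the $K$-subspace $W=\bigcap_nt^n\LL_0$. This subspace is $A$-stable. So $\LL_0/W$ is a lattice in $M_K/W\ne0$. Its fibre is isomorphic to $t^{-1}\LL_0/\LL_0\subset\Pi/\Pi_0$, and (2) holds.
\end{proof}

\subsection{Global sections}
The global sections of a family on a complete curve form an $A$-module. We compute morphisms out of it.

\begin{lemma}
\label{lemma_sections}
Let $\NN$ be a family on a smooth projective curve $C$ with $H^1(C,\NN)=0$. Let $P$ be a module such that $\Hom(N_z,P)=\Ext^1(N_z,P)=0$ for general $z\in C$. Put $h_z(n)=\dim\Hom_A(\NN/\mathfrak m_z^n\NN,P)$. Then
$$\dim\Hom_A(H^0(C,\NN),P)=\sum_{z\in C}h_z(n)\quad\text{for $n\gg0$.}$$
The function $h_z$ is constant if $h_z(1)=0$ or $h_z(1)=h_z(2)$.
\end{lemma}
\begin{proof}
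Let $\KK^i=\Hom_\k(A^{\otimes i},P)\otimes\NN^\vee$, $i\ge0$, with the bar differential $\partial$. The fibre of this complex at $z$ computes $\Ext^\bullet_A(N_z,P)$. Write $X=H^0(C,\NN)$. Serre duality gives
$$H^0(C,\KK^i\otimes\omega_C)=0,\qquad H^1(C,\KK^i\otimes\omega_C)=\Hom_\k(A^{\otimes i}\otimes X,P).$$
Hence the hypercohomology group $\mathbb H^1(C,\KK^\bullet\otimes\omega_C)$ is $\Hom_A(X,P)$.

By assumption the cohomology sheaves $\HH^0$ and $\HH^1$ of $\KK^\bullet$ are torsion. Since all $\KK^i$ are locally free, $\HH^0=0$ and $\HH^1$ is the torsion subsheaf of $\coker\partial^0$. So $\dim\Hom_A(X,P)$ is the length of $\HH^1$. Let $t^{e_j}$ be the elementary divisors of $\partial^0$ at $z$. Then $\HH^1$ has length $\sum_je_j$ at $z$. The kernel of $\partial^0$ modulo $t^n$ is
$$\Hom_{A\otimes\O}(\NN/t^n\NN,\,P\otimes\O/t^n)\cong\Hom_A(\NN/t^n\NN,P).$$
Thus $h_z(n)=\sum_j\min(n,e_j)$, which gives both claims.
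\end{proof}

\section{Primitive families have one parameter}
\label{section_primitive}

To apply Lemma~\ref{lemma_sections} we need complete curves. They are supplied by the next lemma, which is the reason for passing to positive characteristic.

\begin{lemma}
\label{lemma_surface}
Let $S$ be a smooth projective surface over the algebraic closure of a finite field. Let $D_1,D_2$ be disjoint proper closed subsets, and $U\subset S$ a dense open subset. Then some complete irreducible curve in $S$ meets $U$ and is disjoint from $D_1$ or from $D_2$.
\end{lemma}
\begin{proof}
It suffices to find a non-constant morphism $f\colon S\to\P^N$ such that $f(D_i)$ is finite for some $i$. Indeed, take $u\in U$ with $f(u)\notin f(D_i)$ and a general hyperplane through $f(u)$. A component of its preimage through $u$ is the required curve. Fix an ample divisor $H$.

Suppose that, for some $i$, the curves $C_j$ contained in $D_i$ have a negative definite intersection matrix (there may be no such curves). Then there are rational numbers $a_j\ge0$ such that $L=H+\sum a_jC_j$ has degree zero on all $C_j$. This divisor is nef and big. On a projective surface over the algebraic closure of a finite field, nef and big divisors are semiample \cite[Cor.~0.3]{Ke}; this goes back to Artin \cite{Ar}. A multiple of $L$ defines $f$.

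Otherwise each $D_i$ supports a non-zero divisor $E_i$ with $E_i^2\ge0$. Replacing the coefficients by their absolute values does not decrease the square, so we may take $E_i$ effective. Choose positive integers $a,b$ with $(aE_1-bE_2)\cdot H=0$. Since $E_1\cdot E_2=0$, the divisor $aE_1-bE_2$ has non-negative square. By the Hodge index theorem it is numerically trivial. Over our field this implies that it is torsion in the Picard group. So suitable multiples of $E_1$ and $E_2$ are fibres of a morphism $f\colon S\to\P^1$. The closed set $f(D_1)$ misses the point $f(E_2)$, hence is finite.
\end{proof}

The next proposition makes no assumption on the representation type. Its hypotheses involve only modules of bounded dimension, which allows us to change the field.

\begin{prop}
\label{prop_key}
Let $\PP$ be a family of $d$-dimensional bricks. Assume that for every point $x$ of the base
\begin{enumerate}
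\item[(a)] $P_x\in\SS(\PP)$, and $\Ext^1(P_x,P_y)=\Ext^1(P_y,P_x)=0$ for general $y$;
\item[(b)] no proper non-zero submodule or quotient of $P_x$ lies in $\SS(\PP)$.
\end{enumerate}
Then $p(\PP)\le1$. In particular, a primitive family over an algebra that is not strictly wild has exactly one parameter.
\end{prop}
\begin{proof}
The last claim follows from the first and Proposition~\ref{prop_wide}. Suppose that $p(\PP)\ge2$. We may take $\PP$ to be the tautological family on a $\GL_d$-stable subvariety $Z\subset\Br_d(A)$ with $\dim Z\ge d^2+1$. Write $\TT,\FF,\SS$ for the associated classes. The image of a morphism $P_x\to P_y$ lies in $\SS$, so (b) gives
\begin{equation}
\label{eq_schur}
\Hom(P_x,P_y)=0\quad\text{whenever}\quad P_x\not\cong P_y.
\end{equation}

\smallskip
Step 1. We may assume that $\k$ is the algebraic closure of a finite field.

Fix $d$, $\dim A$, and the number and degrees of the equations and inequations defining $Z$. The pair $(A,Z)$ is then given by a finite list of coefficients. Irreducibility of $Z$ and the bound on its dimension are constructible conditions on these coefficients \cite[\S9]{EGA}. The remaining hypotheses are first-order conditions, because ``general $y$'' can everywhere be replaced by ``some $y$''. By Chevalley's theorem, counterexamples of the given size are the geometric points of a constructible subset of an affine space over $\Z$. If this subset is non-empty, it has a point with finite residue field.

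\smallskip
Step 2. We construct a projective surface covered by two open sets.

Choose a surface $V\subset Z$ that meets each orbit in finitely many points. Let $S$ be a smooth projective model of $V$, and $U$ a dense open subset common to $S$ and $V$. Let $W\subset S\times\Rep_d(A)$ be the closure of
$$W^\circ=\{(v,M)\mid v\in U,\ M\cong P_v\}.$$
By the flattening theorem \cite[Th.~5.2.2]{RG} and resolution of singularities of surfaces, we can choose $S$ so that $W\to S$ is flat. After shrinking $U$, the orbit of $P_v$ is dense in the fibre $W_v$ for every $v\in U$.

Let $U_\TT$ and $U_\FF$ be the images in $S$ of the open subsets of $W$ given by $M\in\TT$ and by $M\in\FF$. They are open by flatness, and both contain $U$. We claim that $S=U_\TT\cup U_\FF$.

Take $s\in S$ and a branch at $s$ of a curve meeting $U$. It gives a $K$-point of $U$ and a module $P_K$. A lattice in $P_K$, together with a basis, gives an $R$-point of $W$ whose closed point lies over $s$. So it suffices to find a lattice with fibre in $\TT$ or in $\FF$. Apply Lemma~\ref{lemma_langton}. In case (1) we are done.

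In case (2), a non-zero quotient $Q$ of $P_K$ has a lattice whose fibre $L$ has no non-zero submodule in $\TT$. Since $P_y\in\TT$, we have $\Hom(P_y,L)=0$ for all $y$. Hence $L\in\FF$, and $\Hom(P_y\otimes K,Q)=0$. By (a) we can fix $y$ with $\Hom(P_K,P_y\otimes K)=0$, and then $\Hom(Q,P_y\otimes K)=0$ as well. Consider the scheme of quotients of dimension $\dim_KQ$ of the modules $P_v$, $v\in U$. The quotients having no non-zero maps to or from $P_y$ form an open subscheme. It has a $K$-point, hence a $\k$-point. By (b) this forces $Q=P_K$, and the claim follows.

\smallskip
Step 3. We construct a family on a complete curve with all fibres in $\TT$.

The complements of $U_\TT$ and $U_\FF$ are disjoint. By Lemma~\ref{lemma_surface}, one of these two open sets contains a complete curve that meets $U$. The hypotheses are invariant under duality, which exchanges $\TT$ and $\FF$. So we may assume that the curve lies in $U_\TT$. Let $C$ be its normalization, and $C^\circ\subset C$ the preimage of $U$.

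Let $z\in C\setminus C^\circ$. The scheme $W\times_SC$ has a point $w$ over $z$ whose module lies in $\TT$. This scheme is flat over $C$, so the preimage of $W^\circ$ is dense in it. Choose a curve through $w$ whose general point lies in this preimage. A branch of this curve at $w$ gives a lattice with fibre in $\TT$ after a finite extension of the local field at $z$. By Lemma~\ref{lemma_descent} no extension is needed. Hence the pullback of $\PP$ to $C^\circ$ extends to a family $\NN$ on $C$ with all fibres in $\TT$. Twisting by a line bundle, we arrange that $\NN$ is globally generated and $H^1(C,\NN)=0$.

\smallskip
Step 4. The module $X=H^0(C,\NN)$ lies in $\SS$.

It embeds into a finite sum of fibres over $C^\circ$, so $X\in\FF$. Let $y\in Z$ be general. Since $p(\PP)\ge2$, the module $P_y$ is not isomorphic to any fibre over $C^\circ$. So $\Hom(N_z,P_y)=0$ for $z\in C^\circ$ by \eqref{eq_schur}. The same holds at the finitely many other points, because $N_z\in\TT$. By (a), $\Ext^1(N_z,P_y)=0$ for one, and hence for general, $z$. Lemma~\ref{lemma_sections} now gives $\Hom(X,P_y)=0$. Thus $X\in\TT$.

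\smallskip
Step 5. We obtain a contradiction.

The module $X\in\SS$ has non-zero maps to infinitely many pairwise non-isomorphic modules $P_x$. Let $X'\in\SS$ be a module of least dimension with this property, and take a non-zero map $X'\to P_x$. Its image lies in $\SS$, so it is surjective by (b). Its kernel $X''$ lies in $\SS$ by (a) and the sequence \eqref{eq_kernel}. By \eqref{eq_schur}, a non-zero map $X'\to P_{x'}$ with $P_{x'}\not\cong P_x$ remains non-zero on $X''$. This contradicts the choice of $X'$.
\end{proof}

\section{Main results}
\label{section_main}

\subsection{The dichotomy for bricks}

\begin{theorem}
\label{th_main}
If $A$ is strictly wild, then there is $r$ such that $p_A(rn)\ge n^2+1$ for all $n\ge1$. If $A$ is not strictly wild, then $p_A(d)\le\log_2d$ for all $d\ge1$.
\end{theorem}
\begin{proof}
Simple $n$-dimensional $\k\langle x,y\rangle$-modules depend on $n^2+1$ parameters. A fully faithful functor given by a bimodule of rank $r$ turns them into a family of $rn$-dimensional bricks. By \eqref{eq_fibres} this family has $n^2+1$ parameters too, which proves the first claim.

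We prove the second claim by induction on $d$, for all algebras at once. Let $\MM$ be a family of $d$-dimensional bricks over $Y$. We must show that $p(\MM)\le\log_2d$, and we may assume that $\MM$ is non-constant. Neither dominant base change nor shrinking $Y$ affects $p(\MM)$. So by Lemma~\ref{lemma_quotient} and \eqref{eq_fibres} we may assume the following:
\begin{itemize}
\item $\MM$ has a primitive quotient $\PP$, and all $M_y$ lie in $\SS=\SS(\PP)$;
\item each isomorphism class of fibres of $\MM$ occupies a subset of $Y$ of dimension at most $\dim Y-p(\MM)$.
\end{itemize}

For a simple object $P$ of $\SS$, let $\Sigma(P)$ be the set of simple objects at distance at most $d$ from $P$ in the adjacency graph. This set is finite by Lemma~\ref{lemma_five}. By the same lemma, each of the finitely many one-dimensional $A$-modules belongs to $\Sigma(P)$ for only finitely many $P$. Fix a general point $x\in Y$ and put $\Sigma=\Sigma(P_x)$. As $\PP$ is non-constant, all members of $\Sigma$ have dimension at least $2$.

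By Proposition~\ref{prop_key} we have $p(\PP)=1$. So by \eqref{eq_fibres} there is a subvariety $D\subset Y$ of codimension one on which $P_y\cong P_x$. Applying \eqref{eq_fibres} to $\MM|_D$, we get
$$p(\MM|_D)\ge(\dim Y-1)-(\dim Y-p(\MM))=p(\MM)-1.$$
For $y\in D$ the object $M_y\in\SS$ is indecomposable and has $P_x$ as a composition factor. Hence it lies in $\Filt(\Sigma)$, where its length is at most $d/2$.

Take $A'$ and $T$ from Lemma~\ref{lemma_gabriel} for $\Sigma$ and $n=d$. The algebra $A'$ is not strictly wild. Every $M_y$ with $y\in D$ is the image of an $A'$-brick of dimension $\ell\le d/2$. These bricks form finitely many families, each with at most $\log_2(d/2)$ parameters by induction. The functor $T\otimes_{A'}-$ takes families to families, and it preserves the number of parameters by \eqref{eq_fibres}. Therefore $p(\MM)-1\le\log_2(d/2)$.
\end{proof}

In particular, the direct translation of wildness to bricks gives nothing new.

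\begin{corollary}
Suppose that a functor as in Definition~\ref{def_wild} sends simple modules to bricks and preserves their non-isomorphy. Then $A$ is strictly wild.
\end{corollary}
\begin{proof}
As in the first paragraph of the last proof, $p_A(rn)\ge n^2+1$. This exceeds $\log_2(rn)$ for large $n$.
\end{proof}

\subsection{Families on complete curves}

\begin{definition}
\label{def_separating}
A family $\MM$ on a smooth projective curve $C$ is \emph{separating} if for general $y\in C$
\begin{enumerate}
\item $M_y$ is a brick, and $\Hom(M_z,M_y)=0$ for all $z\in C$ different from $y$;
\item $\MM/\mathfrak m_y^2\MM$ is a non-split self-extension of $M_y$.
\end{enumerate}
For a vector bundle $F$ on $C$ we put $\Phi(F):=H^0(C,F\otimes\MM)$.
\end{definition}

\begin{prop}
\label{prop_embed}
Assume that $A$ is not strictly wild and $\MM$ is separating. Let $F,F'$ be vector bundles with $H^1(C,F\otimes\MM)=0$. Then $\Phi$ induces an isomorphism
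$$\Hom(F,F')\cong\Hom_A(\Phi(F),\Phi(F')).$$
\end{prop}
\begin{proof}
Let $\HH\subset\Phi(F)^*\otimes\MM$ be the sheaf of $A$-linear maps from $\Phi(F)$ to $\MM$. Then $\Hom_A(\Phi(F),\Phi(F'))=H^0(C,F'\otimes\HH)$. Evaluation of sections gives a morphism $F^\vee\to\HH$, and we have to show that it is an isomorphism. It suffices to check that the ranks agree and that $F^\vee\to\Phi(F)^*\otimes\MM$ is injective on all fibres.

For general $y$, Proposition~\ref{prop_wide} allows us to apply Lemma~\ref{lemma_sections} to $\NN=F\otimes\MM$ and $P=M_y$. By Definition~\ref{def_separating}, $h_z(1)=0$ for $z\ne y$, while $h_y(1)=h_y(2)=\rank F$. Hence $\dim\Hom_A(\Phi(F),M_y)=\rank F$, so the ranks agree.

Now let $y$ be any point. Suppose that a non-zero functional $\lambda\colon F_y\to\k$ induces the zero map $\Phi(F)\to M_y$. Let $F_1\subset F$ be the kernel of the corresponding map to the skyscraper sheaf. The connecting map $\delta\colon M_y\to H^1(C,F_1\otimes\MM)$ is then an isomorphism. By Serre duality, $\delta^{-1}$ is induced by an $A$-linear morphism $\psi\colon F_1\otimes\MM\to M_y\otimes\omega_C$. It extends to $F\otimes\MM\to M_y\otimes\omega_C(y)$. Comparing connecting maps, we see that the induced map of the quotients $M_y\to M_y$ is invertible. Take a local section $f$ of $F$ with $\lambda(f(y))=1$. Then $\psi(f\otimes-)\colon\MM\to M_y\otimes\omega_C(y)$ is an isomorphism near $y$. So all fibres near $y$ are isomorphic, contrary to Definition~\ref{def_separating}.
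\end{proof}

\begin{prop}
\label{prop_rational}
If $A$ is not strictly wild, then separating families exist only on $\P^1$.
\end{prop}
\begin{proof}
Let $\MM$ be a separating family on a curve $C$ of genus $g\ge1$.

Case 1: $g\ge2$. We use the vertex-like collection of line bundles from \cite[Section~9]{E}. Take pairwise non-isomorphic line bundles $L_0,\ldots,L_5$ of the same large degree. By Proposition~\ref{prop_embed}, the modules $\Phi(L_i)$ form a semibrick. By Riemann--Roch, for each $i\ge1$ there is a non-split extension $E_i$ of $L_i$ by $L_0$. Then $\Phi(E_i)$ is an extension of $\Phi(L_i)$ by $\Phi(L_0)$. It does not split, since $\Hom_A(\Phi(L_i),\Phi(E_i))=\Hom(L_i,E_i)=0$. This contradicts Lemma~\ref{lemma_five}.

Case 2: $g=1$. Among all counterexamples $(A,C,\MM)$ of genus one, choose one for which the vector bundle $\MM$ has the fewest indecomposable summands. Let $\MM/\MM'$ be the last factor of the Harder--Narasimhan filtration of this bundle, and let $\mu$ be its slope. The subbundle $\MM'$ is $A$-stable. As a bundle it is a direct summand of $\MM$, because $\omega_C$ is trivial.

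The stable bundles $E_z$ of slope $\mu$ are parametrized by an elliptic curve $C'$, and there is an equivalence $\Psi\colon D^b(\coh C)\to D^b(\coh C')$ with $\Psi(E_z)=\O_z[-1]$, see \cite[Th.~3.2]{Br}. We have $\Ext^1(E_z,\MM')=\Hom(\MM',E_z)^*=0$ for all $z$. Hence $\NN=\Psi(\MM')$ is a vector bundle. It inherits an action of $A$, and
$$N_z\cong\Ext^1(\O_z,\NN)\cong\Hom(E_z,\MM')\subset\Phi(E_z^\vee).$$

For general $y$, the bundle $E_y$ is not a stable factor of $\MM/\MM'$, so $\Ext^\bullet(E_y,\MM/\MM')=0$. Therefore $N_y=\Phi(E_y^\vee)$ and $H^1(C,E_y^\vee\otimes\MM)=0$. By Proposition~\ref{prop_embed}, $N_y$ is a brick, and $\Hom(N_y,N_z)=0$ for all $z\ne y$. In the same way $\NN/\mathfrak m_y^2\NN\cong\Phi(\widetilde E_y^\vee)$, where $\widetilde E_y$ is the non-split self-extension of $E_y$. This module has a two-dimensional endomorphism algebra, so it is not $N_y\oplus N_y$.

Thus $\NN^\vee$ is a separating family of $A^{\mathrm{op}}$-modules on $C'$. As a bundle it has as many indecomposable summands as $\MM'$. This contradicts the choice of $\MM$.
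\end{proof}

\subsection{Stable modules}
Let $\theta$ be an additive integer-valued function on $A$-modules. A module $M$ with $\theta(M)=0$ is \emph{semistable} if $\theta\le0$ on its submodules. It is \emph{stable} if $M\ne0$ and $\theta<0$ on its proper non-zero submodules. Stable modules form a semibrick, and those with a given dimension vector have a quasi-projective moduli space \cite{Ki}.

\begin{theorem}
\label{th_stable}
If $A$ is not strictly wild, then every irreducible component of a moduli space of $\theta$-stable $A$-modules is a point or a rational curve.
\end{theorem}
\begin{proof}
A variety of dimension at least two contains non-rational curves. So it is enough to show that every irreducible curve $\Gamma$ in the moduli space is rational. Let $C$ be its smooth projective model. The obstruction to the existence of a universal module at the generic point of $\Gamma$ lies in the Brauer group of $\k(C)$, which is zero by Tsen's theorem. Hence there is a family $\MM$ of stable modules on a dense open subset $C^\circ\subset C$ whose classifying map is an immersion.

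We extend $\MM$ to $C$ with semistable fibres. At a missing point, apply Lemma~\ref{lemma_langton} to the class $\TT$ of modules all of whose quotients have $\theta\ge0$. In any module, a submodule on which $\theta$ is maximal belongs to $\TT$. So in case (2) of the lemma the fibre has $\theta<0$. Then $M_K$, and hence some fibre over $C^\circ$, has a quotient with $\theta<0$, which is impossible. Thus there is a lattice with fibre in $\TT$. This fibre has $\theta=0$, so it is semistable.

The added fibres have finitely many stable factors, so they have no non-zero maps to a general $M_y$. This gives condition (1) of Definition~\ref{def_separating}. Condition (2) holds because the classifying map has non-zero differential. By Proposition~\ref{prop_rational}, $C\cong\P^1$.
\end{proof}

\section{Examples}
\label{section_examples}

Both examples come from a construction that doubles the dimension of bricks and adds one parameter. Fix $q\in\k\setminus\{0,1\}$.

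Let $\Lambda=\Lambda^0\oplus\Lambda^1$ be a finite-dimensional local algebra graded in degrees $0$ and $1$. Put $J=\rad\Lambda$ and
$$A(\Lambda)=\begin{pmatrix}\Lambda^0&0\\ \Lambda^1&\Lambda^0\end{pmatrix}.$$
An $A(\Lambda)$-module is a $\Lambda$-module $B$ with a decomposition $B=B_1\oplus B_2$ over $\Lambda^0$ such that $\Lambda^1B_1\subset B_2$ and $\Lambda^1B_2=0$. For $\Lambda=\k\oplus\k^m$ we get the path algebra of the quiver with two vertices and $m$ parallel arrows.

Define $\Lambda'=\Lambda\oplus\Lambda u\oplus\Lambda v$, where all products of two of $u,v$ vanish and
\begin{equation}
\label{eq_twist}
u\lambda=\lambda u,\qquad v\lambda=q^i\lambda v\qquad(\lambda\in\Lambda^i).
\end{equation}
This algebra is again local. We grade it by placing $\Lambda$ in degree $0$ and $\Lambda u\oplus\Lambda v$ in degree $1$. An $A(\Lambda')$-module is a pair of $\Lambda$-modules $X_1,X_2$ with linear maps $u,v\colon X_1\to X_2$ satisfying \eqref{eq_twist}. Forgetting $\Lambda$ gives a representation of the Kronecker quiver. Conversely, Kronecker modules are the $A(\Lambda')$-modules killed by $J$.

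For $a\in\k^*$ and an $A(\Lambda)$-module $B$, define the $A(\Lambda')$-module $X(a,B)$ by
$$X_1=X_2=B,\qquad u=1,\qquad v|_{B_1}=a,\qquad v|_{B_2}=qa.$$
Since $q\ne1$, the exact functor $X(a,-)$ is fully faithful. If $B$ is a non-simple brick, then $\Lambda^1B_1\ne0$, because $\Lambda^0$ is local. In that case $X(a,B)$ determines $a$ and the isomorphism class of $B$.

\begin{prop}
\label{prop_doubling}
Every brick over $A(\Lambda')$ is either a Kronecker module or isomorphic to $X(a,B)$, where $a\in\k^*$ and $B$ is a non-simple brick over $A(\Lambda)$.
\end{prop}
\begin{proof}
Let $X$ be a brick with $JX\ne0$.

Step 1. The maps $u$ and $v$ are invertible.

A \emph{twist} of a Kronecker module is obtained by multiplying $v$ by a power of $q$. By \eqref{eq_twist}, a homogeneous element of $\Lambda$ acts as a Kronecker morphism from a twist of $X$ to $X$. Regular Kronecker modules correspond to torsion sheaves on $\P^1$. Call such a module \emph{degenerate} if it is supported at the two points where $u$ or $v$ is not invertible. By Kronecker's classification, preinjective modules and degenerate modules are isomorphic to their twists.

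Suppose that $X$ has a non-zero submodule $X'$ which, as a Kronecker module, is a direct summand and is preinjective or degenerate. Let $I$ be the last non-zero module in the sequence $X',JX',J^2X',\ldots$. It is the image of a Kronecker morphism $X'^{\oplus n}\to X'$. Hence $I$ is again preinjective or degenerate, and there is a non-zero Kronecker morphism $X\to I$. Each layer $J^jX/J^{j+1}X$ is a quotient of a sum of twists of $X/JX$, and $I$ is isomorphic to its twists. So there is a non-zero Kronecker morphism $X/JX\to I$. It is $\Lambda$-linear, because $J$ kills both sides. We obtain a non-zero endomorphism of $X$ that kills $JX$, which is impossible.

The preinjective part of $X$ is stable under $\Lambda$, so it is zero. The dual of $X$ is a module of the same kind for $\Lambda^{\mathrm{op}}$ and $q^{-1}$, so $X$ has no preprojective summands either. Thus $X$ is regular. Its degenerate part is stable under $\Lambda$, so it is zero as well.

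Step 2. We determine the action of $v$.

Identify $X_1$ and $X_2$ with one $\Lambda$-module $B$ by means of $u$. Endomorphisms of $X$ are the operators on $B$ that commute with $\Lambda$ and $v$. Let $B(c)$ be the generalized eigenspaces of $v$. They are stable under $\Lambda^0$, and $\Lambda^1B(c)\subset B(qc)$. The operator equal to $c^{-1}v$ on each $B(c)$ is a unipotent endomorphism of $X$. So it is the identity, and $v=c$ on $B(c)$.

Suppose that $N=\Lambda^1B(c/q)$ and $\Lambda^1B(c)$ are both non-zero for some $c$. Since $\Lambda^1N=0$, the module $N$ is a proper $\Lambda^0$-submodule of $B(c)$. By Nakayama's lemma there is a non-zero functional $\varphi$ on $B$ that vanishes on $JB$ and on the eigenspaces other than $B(c)$. Choose a non-zero $b\in N$ with $Jb=0$. Then $\varphi(-)b$ is an endomorphism of rank one, although $\dim B\ge2$. This is a contradiction.

So no eigenspace both receives and emits a non-zero map from $\Lambda^1$. Since $X$ is indecomposable, it follows that $B=B(a)\oplus B(qa)$ for some $a$, with $\Lambda^1B(qa)=0$. Hence $X=X(a,B)$, and $B$ is a brick over $A(\Lambda)$. It is not simple because $JX\ne0$.
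\end{proof}

\begin{example}
\label{ex_sharp}
Put $\Lambda_1=\k\oplus\k^2$, $\Lambda_{n+1}=\Lambda_n'$ and $A_n=A(\Lambda_n)$. Then $A_1$ is the Kronecker algebra. It has one parameter of bricks in dimension $2$, and finitely many bricks in every other dimension. By Proposition~\ref{prop_doubling},
$$p_{A_{n+1}}(2d)=p_{A_n}(d)+1$$
whenever $d\ge2$ and $A_n$ has a brick of dimension $d$. In all remaining dimensions the bricks of $A_{n+1}$ are Kronecker modules. By induction, $p_{A_n}(2^n)=n$ and $p_{A_n}(d)\le n$ for all $d$. In particular, $A_n$ is not strictly wild. This proves Theorem~\ref{th_B}. The first algebra in the sequence that is not brick-tame is $A_2$, of dimension $12$.
\end{example}

\begin{example}
\label{ex_wild}
Take $\Lambda=\k\oplus\k^3$ and $A=A(\Lambda')$, an algebra of dimension $16$. The wild hereditary algebra $A(\Lambda)$ is strictly wild. The functor $X(1,-)$ shows that $A$ is strictly wild too.

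Let $B$ be a non-simple brick over $A(\Lambda)$. Then $X(a,B_2)$ is a proper non-zero submodule of $X(a,B)$, and both have dimension vectors proportional to $(1,1)$. Hence $X(a,B)$ is not stable for any $\theta$. By Proposition~\ref{prop_doubling}, all stable $A$-modules are Kronecker modules. This proves Theorem~\ref{th_D}.
\end{example}

\end{document}
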